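# The optimal rate of projection-free optimization on strongly convex sets is $T^{-4}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** How many linear optimizations over a strongly convex set are needed to minimize a smooth convex function on it? Since Garber and Hazan (2015), the best known error after $T$ calls has been $O(T^{-2})$, even for strongly convex objectives. We prove that the optimal dimension-free rate is $\Theta(T^{-4})$, with or without strong convexity of the objective. More generally, we determine the complexity up to absolute constants for uniformly convex sets of every order and objectives of every Hölder smoothness. The algorithm carries the restart scheme of Kerdreux, d'Aspremont and Pokutta over to the dual space, where the required error bound always holds. The matching lower bound covers all randomized algorithms.

## 1. Problem and results

### 1.1 Setting

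Norms are Euclidean, $\mathbb B(c,r)$ is a closed ball, and constants in $O(\cdot)$ are absolute in all new results.

A compact convex set $C\subset\mathbb R^n$ of diameter at most $D$ is accessed through a linear optimization oracle (LMO). Given $y\ne0$, the oracle returns $v(y)\in\arg\max_{x\in C}\langle y,x\rangle$. Write $\sigma(y)=\max_{x\in C}\langle y,x\rangle$.

For $p\ge2$, call $C$ **$(p,R)$-convex** if it satisfies the scaling inequality
$$\langle y,v(y)-x\rangle\ \ge\ \frac{|y|\,|v(y)-x|^p}{pR^{p-1}}\qquad(x\in C,\ y\neq0).\tag{S}$$
For $p=2$, this says that $C$ is an intersection of balls of radius $R$, that is, $1/R$-strongly convex. For general $p$, it is the supporting-hyperplane form of $p$-uniform convexity. Applying (S) along a diameter gives $\operatorname{diam}C\le p^{1/(p-1)}R\le2R$, so we assume $D\le2R$.

The objective $f:\mathbb R^n\to\mathbb R$ is convex. For some $s\in[1,2]$, its subgradients at any $x,x'$ differ by at most $L|x-x'|^{s-1}$. Thus $s=2$ is the smooth case, and $s=1$ includes all $L/2$-Lipschitz convex functions. A first-order call returns $f(x)$ and a subgradient $g(x)$, and
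$$f(x')\le f(x)+\langle g(x),x'-x\rangle+L|x'-x|^s.\tag{1}$$
The goal is a point $x\in C$ with $f(x)-f_*\le\varepsilon$, where $f_*=\min_Cf$.

### 1.2 Best previous results

The literature is cited from memory. The proofs below do not depend on these results.

* **General sets.** For smooth $f$, the LMO complexity is $\Theta(LD^2/\varepsilon)$ [2]. Conditional gradient sliding attains it with an optimal number of gradients [3]. For Lipschitz $f$, it is $\Theta(L^2D^2/\varepsilon^2)$ [2, 4].
* **Strongly convex sets.** Garber and Hazan [5] proved the rate $O(T^{-2})$ for smooth, strongly convex $f$. They asked whether LMO methods can match the rates of projection methods. The rate $O(T^{-2})$ is also known for smooth convex $f$ on suitably centred sets [6]. If gradient norms are at least $G>0$ on $C$, then $O((1+LR/G)\log(1/\varepsilon))$ calls suffice [7].
* **Uniformly convex sets.** For smooth, strongly convex $f$, Frank–Wolfe has rate $O(T^{-p/(p-1)})$ [8].
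* **Lower bounds.** Halbey et al. [9] showed that $T^{-2}$ is tight for the Frank–Wolfe algorithm itself. Grimmer and Liu [10] constructed, for each $T$, a strongly convex set $S$ on which deterministic LMO methods have error $\Omega(L\operatorname{diam}(S)^2/T^2)$.

The last bound does not show that $T^{-2}$ is optimal at fixed curvature, because $S$ depends on $T$. As I recall the construction, its diameter is of order $R/T$, so the bound reads $\Omega(LR^2/T^4)$. To my knowledge, the gap between $T^{-2}$ and $T^{-4}$ has remained open.

### 1.3 New results

Put
$$\delta=(\varepsilon/L)^{1/s},\qquad \kappa=\frac{2(p-1)}{p+2},\qquad \Phi=\min\Big\{\Big(\frac D\delta\Big)^2,\ \Big(\frac R\delta\Big)^{\kappa}\Big\},$$
and assume $\delta\le D$.

**Theorem 1 (upper bound).** Given $(L,s,D,p,R,\varepsilon)$, a deterministic algorithm returns a convex combination $x$ of LMO answers with $f(x)-f_*\le\varepsilon$. It uses $O(\Phi)$ LMO calls and
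$$O\big((D/\delta)^{2s/(3s-2)}\log\log(16+D/\delta)\big)$$
first-order calls. It needs $O(n)$ memory and $O(n)$ arithmetic operations per call.

Apart from the $\log\log$ factor, this first-order count is optimal even on a Euclidean ball [11].

**Theorem 2 (lower bound).** Let $N$ be an integer with $1\le N\le10^{-11}\Phi$. Let $n\ge10^8N^5$ and $f(x)=2^{s-2}L|x|^s/s$. For every randomized algorithm that knows $f$ and makes at most $N$ LMO calls, there is a $(p,R)$-convex set $C$ of diameter at most $D$ on which the output $\hat x$ satisfies
$$\Pr\big[\operatorname{dist}(\hat x,C)\le\delta\ \text{ and }\ f(\hat x)\le f_*+\varepsilon\big]\le\tfrac14 .$$
This holds even if the algorithm is given a ball of radius $10^{-5}D$ inside $C$.

The LMO complexity is therefore $\Theta(\Phi)$. For smooth objectives on strongly convex sets it is
$$\boxed{\ \Theta\Big(\min\Big\{\frac{LD^2}{\varepsilon},\ \Big(\frac{LR^2}{\varepsilon}\Big)^{1/4}\Big\}\Big).}$$
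Here the hard objective is $L|x|^2/2$, so strong convexity of $f$ does not change the answer. For fixed $L,R,D$, the optimal errors after $T$ LMO calls are:

| Objective | Set | Optimal error |
|---|---|---|
| smooth, convex or strongly convex | strongly convex | $T^{-4}$ |
| Lipschitz, convex | strongly convex | $T^{-2}$ |
| smooth, convex or strongly convex | $p$-uniformly convex | $T^{-(p+2)/(p-1)}$ |

Theorem 1 is the main advance. Relative to [10], Theorem 2 adds randomized algorithms, well-rounded sets, and the full range of $p,s,D,R$.

**Corollary 3.** Let $p=s=2$.

**(a)** If $f$ is $\mu$-strongly convex with $\mu$ known, the first-order count improves to
$$O\big(\sqrt{L/\mu}\,\log\log(16+L/\mu)\,\log(2LD^2/\varepsilon)\big).$$
So the rate is $T^{-4}$ even when $T$ counts calls to both oracles.

**(b)** If $G=|\nabla f(x_*)|>0$ at a minimizer $x_*$, then $O\big((1+\sqrt{LR/G})\log(2LD^2/\varepsilon)\big)$ LMO calls suffice, without knowledge of $G$.

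**(c)** Suppose $f$ is $L$-smooth and $\mu$-strongly convex on $C$, and may be queried only in $C$. Then $O\big((L/\mu)^{5/4}(LR^2/\varepsilon)^{1/4}\big)$ calls to both oracles suffice.

### 1.4 The idea

The source paper [1] combines a scaling inequality for the set with a Hölderian error bound. It runs an inner method until the error falls by a fixed fraction, restarts, and sums a geometric series. It analyses particular Frank–Wolfe variants and does not consider optimal oracle complexity.

We apply this scheme to the dual variable $y$. There the error bound is automatic, and the scaling inequality makes $\sigma$ smooth away from the origin, which permits acceleration. The obstacle is the singularity of $\sigma$ at the origin. We remove it with a second restart loop, in which the output of each run supplies a halfspace that cuts the origin out of the next run (Lemma 8).

Lemma 6 is the standard estimate behind accelerated and universal gradient methods [12]. Separating two oracle counts is the idea of sliding [3], which is also known for bilinear saddle problems [13]. The lower bound builds on the simplex example [2], chain constructions [10, 11], and random rotations [14].

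## 2. Scaling and the dual error bound

**Lemma 4.** Let $q=p/(p-1)$. For $y\neq0$ and all $y'$,
$$\sigma(y')\le\langle v(y),y'\rangle+R\,\frac{|y'-y|^q}{|y|^{q-1}}.\tag{2}$$
The inequality also holds with $(q,R)$ replaced by $(1,D)$.

*Proof.* Let $v'$ maximize $\langle y',\cdot\rangle$ on $C$, and put $v=v(y)$ and $t=|v'-v|$. By (S),
$$\sigma(y')-\langle v,y'\rangle=\langle y'-y,v'-v\rangle-\langle y,v-v'\rangle\le|y'-y|\,t-\frac{|y|t^p}{pR^{p-1}}.$$
The maximum of the right side over $t\ge0$ is $R|y'-y|^q/(q|y|^{q-1})$. For the second claim, use $t\le D$. ∎

Put $\chi(r)=2/(3r-2)$, which lies in $[1/2,2]$ for $r\in[1,2]$. Then $\chi(p/(p-1))=\kappa$ and $\chi(1)=2$. To prove Theorem 1, it therefore suffices to use $O((R/\delta)^{\chi(q)})$ LMO calls whenever (2) holds with $q\in[1,2]$ and $D\le2R$.

Fix a working accuracy $\eta>0$ and set
$$\delta_\eta=(\eta/L)^{1/s},\qquad\rho=\eta/\delta_\eta .$$

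**Definition.** A pair $(z,x)\in\mathbb R^n\times C$ **covers** a set $Y$ if
$$f(z)+\langle y,z-x\rangle\le f_*+\eta\qquad\text{for all }y\in Y.$$

Fix a minimizer $x_*$ and a subgradient $g_*\in\partial f(x_*)$ such that $\langle g_*,x-x_*\rangle\ge0$ on $C$.

**Lemma 5.**

(i) If $x_0\in C$ and $f(x_0)-f_*\le6\eta$, then $|g(x_0)-g_*|\le7\rho$.

(ii) If $(z,x)$ covers $\mathbb B(-g_*,\rho)$, then $f(x)-f_*\le3\eta$.

Since $\rho=L^{1/s}\eta^{1-1/s}$, part (i) is a Hölderian error bound for the dual variable.

*Proof.* Let $E(z)=f(z)-f_*-\langle g_*,z-x_*\rangle\ge0$. By (1),
$$E(z')\le E(z)+\langle g(z)-g_*,z'-z\rangle+L|z'-z|^s.\tag{3}$$
Take a step of length $\delta_\eta$ from $z$ in the direction $g_*-g(z)$. Since $E(z')\ge0$,
$$|g(z)-g_*|\le(E(z)+\eta)/\delta_\eta.\tag{4}$$
This proves (i), because $E(x_0)\le f(x_0)-f_*$.

For (ii), maximizing the covering inequality over the ball gives
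$$E(z)+\langle g_*,x-x_*\rangle+\rho|z-x|\le\eta.$$
All three terms are nonnegative, so $E(z)\le\eta$ and $|z-x|\le\delta_\eta$. Hence $|g(z)-g_*|\le2\rho$ by (4), and $L|z-x|^s\le\rho|z-x|$. Now (3) gives
$$f(x)-f_*=E(x)+\langle g_*,x-x_*\rangle\le E(z)+3\rho|z-x|+\langle g_*,x-x_*\rangle\le3\eta.\qquad∎$$

## 3. Covering a set that avoids the origin

**Lemma 6.** Let $U$ be convex, $r\in[1,2]$, and $H,d>0$. Suppose each $u\in U$ has an affine function $\ell_u$ satisfying
$$\ell_u\le\varphi\le\ell_u+H|\cdot-u|^r\quad\text{on }U.$$
Let $M\ge(16Hd^r/\eta)^{\chi(r)}$ be an integer, and put $A_k=k^2/M^2$ and $a_k=A_k-A_{k-1}$. For arbitrary $u_0,\dots,u_M\in U$, define
$$\hat u_k=\frac1{A_k}\Big(\sum_{i=1}^{k-1}a_iu_i+a_ku_{k-1}\Big).\tag{5}$$
Then
$$\varphi\Big(\sum_{k=1}^Ma_ku_k\Big)\le\sum_{k=1}^Ma_k\ell_{\hat u_k}(u_k)+\frac\eta4+\frac{\eta}{4d^2}\sum_{k=1}^M|u_k-u_{k-1}|^2 .$$

*Proof.* Put $\bar u_0=u_0$, $\bar u_k=A_k^{-1}\sum_{i=1}^ka_iu_i$, and $t_k=|u_k-u_{k-1}|$. Then $|\bar u_k-\hat u_k|=a_kt_k/A_k\le2t_k/k$. Also $A_k(2/k)^r\le4M^{-r}$. Therefore
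$$\begin{aligned}A_k\varphi(\bar u_k)&\le A_k\ell_{\hat u_k}(\bar u_k)+4HM^{-r}t_k^r\\&\le A_{k-1}\varphi(\bar u_{k-1})+a_k\ell_{\hat u_k}(u_k)+4HM^{-r}t_k^r.\end{aligned}$$
Sum over $k$, and use $t^r\le\tau^r(1+t^2/\tau^2)$ with $\tau=d/\sqrt M$. The error terms total at most
$$4Hd^rM^{1-3r/2}\Big(1+d^{-2}\sum_k t_k^2\Big).$$
By the choice of $M$, the prefactor is at most $\eta/4$. ∎

### Procedure COVER

The inputs are:

* a point $x_0\in C$ within distance $d$ of some minimizer;
* a closed convex set $Y$ and a point $y_0\in Y$, such that $Y\subset\mathbb B(y_0,d')$ and $|y|\ge\omega>0$ on $Y$.

Set $z_0=x_0$, $\beta=\eta/(4d^2)$, $\beta'=\eta/(4d'^2)$, and
$$M=\Big\lceil\Big(\frac{16Ld^s}{\eta}\Big)^{\chi(s)}\Big\rceil,\qquad N=\Big\lceil\Big(\frac{16R\,d'^{\,q}}{\omega^{q-1}\eta}\Big)^{\chi(q)}\Big\rceil.\tag{6}$$

Each oracle follows its own schedule. Partition $(0,1]$ in two ways:
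$$I_k=\Big(\frac{(k-1)^2}{M^2},\frac{k^2}{M^2}\Big],\qquad I'_l=\Big(\frac{(l-1)^2}{N^2},\frac{l^2}{N^2}\Big].$$
Let $a_k$, $a'_l$ and $w_{kl}$ be the lengths of $I_k$, $I'_l$ and $I_k\cap I'_l$. There are fewer than $M+N$ nonempty cells $I_k\cap I'_l$. Process them from left to right as follows.

1. When $I_k$ begins, form $\hat z_k$ from $z_0,\dots,z_{k-1}$ by (5). Query $f$ there to obtain $g_k=g(\hat z_k)$ and $\ell_k(z)=f(\hat z_k)+\langle g_k,z-\hat z_k\rangle$.
2. When $I'_l$ begins, form $\hat y_l\in Y$ from $y_0,\dots,y_{l-1}$ by (5), using the weights $a'_l$. Query $v_l=v(\hat y_l)$.
3. On the cell $I_k\cap I'_l$, let $(z_{kl},y_{kl})$ be the saddle point, minimizing over $z\in\mathbb R^n$ and maximizing over $y\in Y$, of
$$S_{kl}(z,y)=\ell_k(z)+\frac\beta{a_k}|z-z_{k-1}|^2+\langle y,z-v_l\rangle-\frac{\beta'}{a'_l}|y-y_{l-1}|^2 .$$
4. When $I_k$ ends, set $z_k=\sum_lw_{kl}z_{kl}/a_k$. When $I'_l$ ends, set $y_l=\sum_kw_{kl}y_{kl}/a'_l$.

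Return $\bar z=\sum_ka_kz_k$ and $\bar x=\sum_la'_lv_l\in C$.

Step 3 is explicit. With $P=a_k/(2\beta)$ and $Q=2\beta'/a'_l$,
$$y_{kl}=\Pi_Y\Big(\frac{z_{k-1}-v_l-Pg_k+Qy_{l-1}}{P+Q}\Big),\qquad z_{kl}=z_{k-1}-P(g_k+y_{kl}).$$
Our sets $Y$ will be balls, or balls cut by one halfspace, so the projection $\Pi_Y$ costs $O(n)$ operations. All averages can be kept as running sums.

**Lemma 7.**

(a) COVER makes $M$ first-order calls and $N$ LMO calls, and $(\bar z,\bar x)$ covers $Y$.

(b) A ball $Y=\mathbb B(0,d')$ with $d'\le\eta/(4d)$ can be covered with no LMO calls, by running COVER with $y_0=0$, $N=1$ and $v_1:=x_0$.

*Proof.* Let $x^\circ$ be a minimizer with $|x^\circ-x_0|\le d$, and fix $y\in Y$. Strong convexity and strong concavity give
$$S_{kl}(z_{kl},y)+\frac{\beta'}{a'_l}|y-y_{kl}|^2\le S_{kl}(z_{kl},y_{kl})\le S_{kl}(x^\circ,y_{kl})-\frac\beta{a_k}|x^\circ-z_{kl}|^2.$$
Expanding, and using $\ell_k(x^\circ)\le f_*$, we get
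$$\begin{aligned}&\ell_k(z_{kl})+\langle y,z_{kl}-v_l\rangle-f_*+\langle y_{kl},v_l-x^\circ\rangle\\
&\quad\le\frac\beta{a_k}\big(|x^\circ-z_{k-1}|^2-|x^\circ-z_{kl}|^2-|z_{kl}-z_{k-1}|^2\big)\\
&\qquad+\frac{\beta'}{a'_l}\big(|y-y_{l-1}|^2-|y-y_{kl}|^2-|y_{kl}-y_{l-1}|^2\big).\end{aligned}$$
Multiply by $w_{kl}$ and sum over the cells. By Jensen's inequality, we may replace $z_{kl}$ by $z_k$ and $y_{kl}$ by $y_l$ in the negative squares. The distances to $x^\circ$ and to $y$ then telescope.

Write $\bar y=\sum_l a'_ly_l$, $V=\beta\sum_k|z_k-z_{k-1}|^2$ and $V'=\beta'\sum_l|y_l-y_{l-1}|^2$. Since $\beta d^2+\beta'd'^2=\eta/2$, we obtain
$$\sum_ka_k\ell_k(z_k)+\langle y,\bar z-\bar x\rangle-f_*+\sum_la'_l\langle v_l,y_l\rangle-\langle\bar y,x^\circ\rangle\le\frac\eta2-V-V'.\tag{7}$$
Lemma 6 applied to $f$, using (1), gives
$$f(\bar z)\le\sum_ka_k\ell_k(z_k)+\frac\eta4+V.\tag{8}$$
Lemma 6 applied to $\sigma$ on $Y$, using (2) with $H=R/\omega^{q-1}$, gives
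$$\langle\bar y,x^\circ\rangle\le\sigma(\bar y)\le\sum_la'_l\langle v_l,y_l\rangle+\frac\eta4+V'.\tag{9}$$
Adding (7), (8) and (9) yields $f(\bar z)+\langle y,\bar z-\bar x\rangle\le f_*+\eta$. This proves (a).

In case (b), (7) and (8) are unchanged. The inequality between the outer terms of (9) holds directly, because $\bar y=y_1$ and $\langle y_1,x^\circ-x_0\rangle\le d'd\le\eta/4$. ∎

## 4. The two restart loops

The next lemma covers a ball centred at the singularity while making all its LMO queries away from it.

**Lemma 8 (inner restart).** Let $0<r<r'$, and suppose $(z,x)$ covers $\mathbb B(0,r)$. One run of COVER with $d'=r'$ and $\omega=r$, together with two evaluations of $f$, yields a pair covering $\mathbb B(0,r')$.

*Proof.* Choose a unit vector $u$ with $z-x=|z-x|u$. If $\langle y,u\rangle\le r$, then $\langle y,z-x\rangle\le\langle ru,z-x\rangle$. So $(z,x)$ covers this entire halfspace.

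The rest of $\mathbb B(0,r')$ lies in the convex cap
$$Y=\{y:\ |y|\le r',\ \langle y,u\rangle\ge r\}.$$
On $Y$ we have $|y|\ge r$ and $|y-ru|^2\le|y|^2-r^2\le r'^2$. Run COVER on $Y$ with $y_0=ru$ to obtain a pair $(z',x')$.

Every $y\in\mathbb B(0,r')$ is now covered by one of the two pairs. Define
$$h(t,y)=(1-t)\big[f(z)+\langle y,z-x\rangle\big]+t\big[f(z')+\langle y,z'-x'\rangle\big].$$
This function is affine in each variable, so the minimax theorem gives
$$\min_{t\in[0,1]}\max_{|y|\le r'}h(t,y)=\max_{|y|\le r'}\min_{t\in[0,1]}h(t,y)\le f_*+\eta .$$
The optimal $t$ on the left minimizes
$$(1-t)f(z)+tf(z')+r'\big|(1-t)(z-x)+t(z'-x')\big|,$$
and finding it reduces to a quadratic equation. By convexity of $f$, the pair $(1-t)(z,x)+t(z',x')$ covers $\mathbb B(0,r')$. ∎

**Lemma 9 (halving the error).** Suppose $\delta_\eta\le D$. Let $x_0\in C$ satisfy $f(x_0)-f_*\le6\eta$ and lie within a known distance $d\le D$ of a minimizer. Then we can find $x\in C$ with $f(x)-f_*\le3\eta$ using $O((R/\delta_\eta)^{\chi(q)})$ LMO calls and
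$$O\big((1+(d/\delta_\eta)^{s\chi(s)})\log\log(16+d/\delta_\eta)\big)$$
first-order calls.

*Proof.* Put $c=-g(x_0)$. By Lemma 5(i), $\mathbb B(-g_*,\rho)\subset\mathbb B(c,8\rho)$. By Lemma 5(ii), it suffices to cover the larger ball.

*Case A: $|c|\ge16\rho$.* Run COVER on $\mathbb B(c,8\rho)$ with $y_0=c$, $d'=8\rho$ and $\omega=|c|/2\ge d'$. By (6), $N\le1+(128R/\delta_\eta)^{\chi(q)}$.

*Case B: $|c|<16\rho$.* It suffices to cover $\mathbb B(0,24\rho)$. Define
$$r_j=24\rho\cdot2^{-(2^j+j-1)}\qquad(j\ge0).$$
Then $r_0=24\rho$ and $r_j^2/r_{j+1}=96\rho\,2^{-j}$. Let $J$ be the least index with $r_J\le\eta/(4d)$, so that $J=O(\log\log(16+d/\delta_\eta))$.

Cover $\mathbb B(0,r_J)$ by Lemma 7(b). Then, for $j=J-1,\dots,0$, use Lemma 8 to pass from radius $r_{j+1}$ to radius $r_j$. Since $q\le2$, we have $r_j^q/r_{j+1}^{q-1}\le r_j^2/r_{j+1}$. By (6), the total number of LMO calls is at most
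$$J+\sum_{j\ge0}\big(1536\cdot2^{-j}R/\delta_\eta\big)^{\chi(q)}=O\big((R/\delta_\eta)^{\chi(q)}\big).$$
Here we used $\chi(q)\in[1/2,2]$ and $d,\delta_\eta\le2R$.

In either case there are at most $J+1$ runs of COVER. Each costs $M+O(1)$ first-order calls, where $M\le1+(16(d/\delta_\eta)^s)^{\chi(s)}$. ∎

**Proof of Theorem 1.** Obtain a point $x'\in C$ from one LMO call. If $g(x')=0$, return it. Otherwise set $x_0=v(-g(x'))$. By (1) and convexity,
$$f(x_0)\le f(x')+\langle g(x'),x_*-x'\rangle+LD^s\le f_*+LD^s.$$

Let $K=\lceil\log_2(LD^s/\varepsilon)\rceil$. For $i=K-1,\dots,0$, apply Lemma 9 with $\eta_i=2^i\varepsilon/3$ and $d=D$, restarting from the previous output. Phase $i$ reduces the error bound from $2^{i+1}\varepsilon$ to $2^i\varepsilon$.

We have $\delta_{\eta_i}=(2^i/3)^{1/s}\delta\le D$. The LMO bounds therefore form a geometric series with ratio $2^{-\chi(q)/s}\le2^{-1/4}$, whose sum is $O((R/\delta)^{\chi(q)})$. The first-order bounds sum in the same way. Choosing the better of the two pairs $(q,R)$ in Lemma 4 gives $O(\Phi)$ LMO calls. Every feasible point we formed is a convex combination of LMO answers. ∎

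**Remark (unknown curvature).** As in [1], the geometric parameters need not be known. They enter only through the second inequality in (9), which one extra LMO call can test. Repeat each run of COVER with $N=1,2,4,\dots$ until the test passes. This multiplies the LMO bound by a constant and the first-order bound by $O(\log(2+D/\delta))$.

**Proof of Corollary 3.** Use $q=2$ throughout.

(a) In each phase take $d=\min\{D,\sqrt{12\eta/\mu}\}$, which is valid by strong convexity. Then $d/\delta_\eta\le\sqrt{12L/\mu}$. Sum the bound of Lemma 9 over the $K$ phases.

(b) Here $\rho^2=L\eta$. If $\rho\le G/23$, then $|c|\ge G-7\rho\ge16G/23\ge16\rho$. So Case A applies with $\omega\ge G/4$, and (6) gives $N\le1+64\sqrt{LR/G}$. All other phases have $\delta_\eta>G/(23L)$, so their costs sum geometrically to $O(\sqrt{LR/G})$.

(c) Put $\theta=\mu/L$ and $\Delta_t=(1-\theta/2)^tLD^2$, and initialize $x_0$ as above. Obtain $x_{t+1}$ by applying Theorem 1, with accuracy $\theta\Delta_t/2$, to the explicit quadratic
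$$Q_t(x)=f(x_t)+\langle\nabla f(x_t),x-x_t\rangle+\tfrac L2|x-x_t|^2.$$
This queries $f$ only at $x_t\in C$. We have $f\le Q_t$ on $C$, and strong convexity gives
$$Q_t(x_t+\theta(x_*-x_t))\le f(x_t)-\theta(f(x_t)-f_*).$$
By induction, $f(x_t)-f_*\le\Delta_t$. The total cost is
$$\sum_{t:\,\Delta_t>\varepsilon}O\big((LR^2/(\theta\Delta_t))^{1/4}\big)=O\big(\theta^{-5/4}(LR^2/\varepsilon)^{1/4}\big).\qquad∎$$

## 5. Proof of the lower bound

The objective in Theorem 2 belongs to our class, by the standard fact that subgradients of $|x|^s/s$ are $(s-1)$-Hölder with constant $2^{2-s}$.

Put $m=4N$ and $B=D/8000$. Since $m\le10^{-10}\Phi$ and $\kappa\le2$,
$$\delta\sqrt m\le B/12,\qquad\delta\le B/24,\qquad10^5\,\delta\,m^{1/\kappa}\le R.\tag{10}$$

### Step 1: the set

Fix a unit vector $e_0$, known to the algorithm. Let $e_1,\dots,e_m$ be orthonormal vectors in $e_0^\perp$, and put $u=m^{-1/2}\sum_{i=1}^me_i$. On the simplex
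$$\Lambda=\Big\{(t,\lambda)\in\mathbb R_+\times\mathbb R_+^m:\ t+\sum_i\lambda_i=1\Big\}$$
define
$$\begin{aligned}c(t,\lambda)&=20Bt\,e_0+10\delta\sqrt m\sum_i\lambda_ie_i,\\ r(t,\lambda)&=Bt(1-t)+\delta\Big(2-\sum_i\frac im\lambda_i-\frac{|\lambda|^2}{4m}\Big).\end{aligned}$$
Then $0<r\le\min\{B,\ Bt+2\delta\}$. Let
$$C=\bigcup_{(t,\lambda)\in\Lambda}\mathbb B\big(c(t,\lambda),r(t,\lambda)\big).$$
This set is compact, and it is convex because $c$ is affine and $r$ is concave. It lies in $\mathbb B(0,22B)$, so its diameter is at most $D$.

The choice $t=1/2$, $\lambda_i=1/(2m)$ gives centre $10Be_0+5\delta u$ and radius at least $B/4+\delta$. Hence $C$ contains the fixed ball $\mathbb B(10Be_0,B/12)$, whose radius exceeds $10^{-5}D$. The choice $t=0$, $\lambda_i=1/m$ shows that $10\delta u\in C$.

### Step 2: the set is $(p,R)$-convex

Fix a unit vector $y$. Let $(t,\lambda)$ maximize the strictly concave quadratic $F_y=\langle y,c\rangle+r$ on $\Lambda$. Then $v=c(t,\lambda)+r(t,\lambda)y$ maximizes $\langle y,\cdot\rangle$ on $C$.

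Write any $x\in C$ as $c(t',\lambda')+r'w$, with $r'=r(t',\lambda')$ and $|w|\le1$. By optimality of $(t,\lambda)$,
$$\begin{aligned}\Gamma:=\langle y,v-x\rangle&=F_y(t,\lambda)-F_y(t',\lambda')+r'(1-\langle y,w\rangle)\\&\ge B(t-t')^2+\frac\delta{4m}|\lambda-\lambda'|^2+\frac{r'}2|y-w|^2.\end{aligned}$$
Also $|r(t,\lambda)-r'|\le B|t-t'|+2\delta\sqrt m\,|\lambda-\lambda'|$. Hence $|v-x|\le T_1+T_2+T_3$, where
$$T_1=21B|t-t'|,\qquad T_2=12\delta\sqrt m\,|\lambda-\lambda'|,\qquad T_3=r'|y-w|.$$
Using $|t-t'|\le1$, $|\lambda-\lambda'|\le\sqrt2$, $|y-w|\le2$ and $p\ge2$, we find
$$\begin{aligned}(3T_1)^p&\le(63B)^p\,\Gamma/B\le(63^2B)^{p-1}\Gamma,\\
(3T_2)^p&\le(36\delta\sqrt m)^p\,2^{(p-2)/2}\,(4m/\delta)\,\Gamma\le(5184\,\delta\,m^{1/\kappa})^{p-1}\Gamma,\\
(3T_3)^p&\le3(6r')^{p-1}\Gamma\le(18B)^{p-1}\Gamma.\end{aligned}$$
By (10) and $B\le R/4000$, each right side is at most $R^{p-1}\Gamma$. Thus $|v-x|^p\le R^{p-1}\Gamma$. This shows that $v$ is the unique maximizer and proves (S).

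### Step 3: one call reveals at most one new direction

Put $\tau=1/(50m^{3/2})$. Suppose $y$ is a unit vector with $|\langle y,e_i\rangle|\le\tau$ for all $i\ge k$, where $k\geq1$. For every $i>k$, everywhere on $\Lambda$,
$$\frac{\partial F_y}{\partial\lambda_k}-\frac{\partial F_y}{\partial\lambda_i}\ge-20\delta\sqrt m\,\tau+\frac\delta m-\frac\delta{2m}=\frac{\delta}{10m}>0.$$
Moving mass from $\lambda_i$ to $\lambda_k$ therefore increases $F_y$. So the maximizer has $\lambda_i=0$ for all $i>k$.

### Step 4: random directions stay hidden

Choose the frame $(e_1,\dots,e_m)$ uniformly at random, and fix the algorithm's random seed. We may assume that the algorithm makes exactly $N$ queries, all of unit length.

Consider a simulated run in which the $k$-th query $y_k$ is answered by maximizing $F_{y_k}$ only over the face $\{\lambda_i=0\text{ for }i>k\}$. Let $y_{N+1}=\hat x$ be the output. In this run, $y_k$ depends only on $e_1,\dots,e_{k-1}$.

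Conditionally on those vectors, each $e_i$ with $i\ge k$ is uniform on the unit sphere of a subspace of dimension at least $n-m$. The conditional mean of $\langle y_k,e_i\rangle^2$ is thus at most $|y_k|^2/(n-m)$. By Markov's inequality and a union bound, the event
$$|\langle y_k,e_i\rangle|\le\tau|y_k|\qquad(1\le k\le N+1,\ \ k\le i\le m)\tag{11}$$
fails with probability at most $m^2/(\tau^2(n-m))\le1/4$. On this event, Step 3 and induction on $k$ show that the simulated run coincides with the true run.

### Step 5: on the event (11), the algorithm fails

Let $\xi=u+e_0/10$, so that $|\xi|\le1.01$. Every $x\in\mathbb B(c(t,\lambda),r(t,\lambda))$ satisfies
$$\langle\xi,x\rangle\ge2Bt+10\delta(1-t)-1.01(Bt+2\delta)\ge7.98\,\delta.$$
If $\operatorname{dist}(\hat x,C)\le\delta$, it follows that $\langle\xi,\hat x\rangle\ge6.97\,\delta$.

The component of $\xi$ in $\operatorname{span}(e_0,\dots,e_N)$ has norm $\sqrt{1/4+1/100}$. So (11) gives
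$$\langle\xi,\hat x\rangle\le\big(\sqrt{0.26}+\sqrt m\,\tau\big)|\hat x|\le0.52\,|\hat x|.$$
Hence $|\hat x|>13\delta$. Since $10\delta u\in C$,
$$f(\hat x)-f_*\ge2^{s-2}\,\frac{13^s-10^s}{s}\,L\delta^s\ge\tfrac32\varepsilon.$$

For every seed, the algorithm thus succeeds with probability at most $1/4$ over the frame. Averaging over seeds, there is a fixed frame on which it succeeds with probability at most $1/4$. This proves Theorem 2. ∎

## 6. Scope

The results concern exact oracles, the Euclidean norm, and bounds independent of the dimension. Theorem 1 may evaluate $f$ outside $C$, while Corollary 3(c) obtains the $T^{-4}$ rate for strongly convex objectives without doing so. The LMO complexity is determined up to absolute constants, which I have not optimized. I do not know whether the $\log\log$ factor in the accompanying first-order count can be removed.
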